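\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\cN}{\mathcal{N}}
\newcommand*{\cS}{\mathcal{S}}
\newcommand*{\Op}{\operatorname{Op}}
\newcommand*{\Oi}{O(T^{-\infty})}

\title{Explicit Formulas of Degree Less Than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M41, 11M26, 11F66, 35S05}
\keywords{Weil explicit formula; $L$-data; converse theorem;
local functional equation; iterated commutators}

\begin{document}

\begin{abstract}
Booker axiomatized $L$-functions through their explicit formulas.
He classified the resulting positive $L$-data of degree less than $5/3$
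and left the degrees between $5/3$ and $2$ open.
We complete the classification below degree $2$: the only nonzero examples
are shifts of primitive Dirichlet $L$-functions.
This follows from a local theorem. If a Dirichlet series satisfies a
functional equation of nonintegral degree $0<d<2$ on one interval of length
$T^{\theta}$ at height $T$, where $\theta>d/2$, then its coefficients with
index of size $T^{d/2}$ are smaller than any power of $T$.
As an application, for $r/2<k<r$, an automorphic $L$-function of degree $r$
has a zero of order not divisible by $k$ in every such interval with
$\theta>r/(2k)$ and $T$ large.
\end{abstract}

\maketitle

\section{Introduction}

Weil's explicit formula \cite{We} for an $L$-function is an identity of the shape
\begin{equation}\label{eq_101}
\sum_{z}m(z)\int_{-\infty}^{\infty}g(x)e^{izx}\,dx
=2\Re\left[\int_0^\infty K(x)\bigl(g(0)-g(x)\bigr)dx
-\sum_{n=1}^\infty f(n)g(\log n)\right].
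\end{equation}
Here $m(z)$ is the order of the completed $L$-function at $1/2+iz$,
the numbers $f(n)$ come from its logarithmic derivative and its conductor,
and $K$ comes from its gamma factor.
Booker \cite[Definition~1.3]{Bo} turned this identity into a definition.
An \emph{$L$-datum} is a triple $F=(f,K,m)$ of functions
$f:\Z_{>0}\to\C$, $K:\R_{>0}\to\C$ and $m:\C\to\R$
with the following properties.
\begin{itemize}
\item[(A1)] $f(1)\in\R$, $f(n)\log^k n\ll_k1$ for all $k>0$, and
$\sum_{n\le x}|f(n)|^2\ll_\varepsilon x^\varepsilon$ for all $\varepsilon>0$.
\item[(A2)] $xK(x)$ extends to a Schwartz function on $\R$ that is real at $0$.
\item[(A3)] The support of $m$ is discrete and lies in a horizontal strip,
$\sum_{|\Re z|\le T}|m(z)|$ grows at most polynomially,
and $m(z)\in\Z$ with finitely many exceptions.
\item[(A4)] \eqref{eq_101} holds for all $g\in C_c^\infty(\R)$
with $g(-x)=\overline{g(x)}$.
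\end{itemize}
The datum is \emph{positive} if $m(z)\ge0$ with finitely many exceptions.
Its \emph{degree} is $d_F=2\lim_{x\downarrow0}xK(x)$, and its $L$-function is
\[
L_F(s)=\sum_{n=1}^\infty\frac{a_F(n)}{n^{s}}
:=\exp\Bigl(\sum_{n=2}^\infty\frac{f(n)}{\log n}\,n^{1/2-s}\Bigr)
\qquad(\Re s>1).
\]
Positive $L$-data include the Selberg class and all cuspidal automorphic
$L$-functions. Their gamma factors need not be products of gamma functions,
and their $L$-functions may have branch points. This makes it possible to
take roots and quotients, so that classification theorems for $L$-data give
information on zeros.

For the Selberg class, the degrees $d<1$ were treated by Conrey and Ghosh
\cite{CG}, and the degree $1$ by Kaczorowski and Perelli \cite{KP99};
see also Soundararajan \cite{So}.
Kaczorowski and Perelli then excluded $1<d<5/3$ in \cite{KP02} and
$1<d<2$ in \cite{KP11}, also for the extended Selberg class.
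Balasubramanian and Raghunathan \cite{BR} announced another proof of the last
result, for a larger class of series whose gamma factors are still built from
finitely many gamma functions.
For positive $L$-data, Booker \cite[Theorem~1.7]{Bo} obtained the
classification for $d<5/3$. He suggested that the intricate argument of
\cite{KP11} might extend it to $d<2$, but left this open.
Our first result settles the question.

\begin{theorem}\label{thm_1}
Let $F$ be a positive $L$-datum of degree $d<2$.
Then either $d=0$ and $L_F=1$, or $d=1$ and $L_F(s)=L(s+it,\chi)$
for a primitive Dirichlet character $\chi$ and a real number $t$.
\end{theorem}

The $L$-functions of modular forms show that the bound $2$ cannot be raised.
\medskip

We do not adapt \cite{KP11}. The results above use the functional equation
at all large heights, whereas we find an obstruction on a single short interval.
Call a smooth real function $\Theta$, defined for large $t$,
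a \emph{phase of degree $d$} if, for some $c\in\R$,
\begin{equation}\label{eq_102}
\partial_t^j\bigl(\Theta'(t)-d\log t-c\bigr)\ll_j t^{-j-1}
\qquad(j\ge0).
\end{equation}
Let $L(s)=\sum a(n)n^{-s}$ converge absolutely in some half-plane.
Fix a phase $\Theta$ and constants $0<\theta<1$ and $C>0$.
We say that a height $T$ is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] $L$ extends continuously to the half-strip
$\Re s\ge1/2$, $|\Im s-T|\le T^\theta$, is holomorphic in its interior,
and satisfies $|L(s)|\le T^C$ there.
\item[(R2)] There is a constant $\omega_T$ of modulus one such that
\[
L(\tfrac12+it)=\omega_T\,e^{-i\Theta(t)}\,\overline{L(\tfrac12+it)}
\qquad(|t-T|\le T^\theta).
\]
\end{itemize}

\begin{theorem}[Local obstruction]\label{thm_2}
Suppose that $\Theta$ has degree $d\in(0,2)\setminus\{1\}$ and that
$d/2<\theta<1$. Let $B\ge1$ and $N\ge1$. Then, for every regular height $T$,
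\[
a(n)\ll T^{-N}\qquad(B^{-1}T^{d/2}\le n\le BT^{d/2}),
\]
with an implied constant independent of $T$ and $n$.
\end{theorem}

No Euler product is assumed, the abscissa of absolute convergence is arbitrary,
and $L$ need not continue anywhere outside the half-strip.
We can therefore also measure the failure of positivity.

\begin{theorem}\label{thm_3}
Let $F$ be any $L$-datum of degree $d\in(0,2)\setminus\{1\}$,
and let $d/2<\theta<1$. Then there are arbitrarily large $T$ for which
\[
\#\{z: m(z)<0,\ T\le\Re z\le2T\}\gg T^{1-\theta}.
\]
\end{theorem}

From his classification, Booker deduced that a cuspidal $L$-function of degree
$3$ has infinitely many zeros of odd order \cite[Corollary~1.8]{Bo}.
In degree $r$, the same deduction gives infinitely many zeros of order not
divisible by $k$ when $3r/5<k<r$.
Theorem~\ref{thm_2} enlarges this range and locates the zeros.

\begin{theorem}\label{thm_4}
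Let $\mathcal L$ be a product of $L$-functions of unitary cuspidal automorphic
representations of general linear groups over $\mathbb Q$, of total degree $r$.
Let $k$ be an integer with $r/2<k<r$, and let $r/(2k)<\theta<1$.
Then, for all large $T$, there is a zero $\rho$ of $\mathcal L$ with
$|\Im\rho-T|\le T^\theta$ whose order is not divisible by $k$.
\end{theorem}

The first pairs outside the earlier range are $(r,k)=(5,3)$ and $(7,4)$.
For $r=3$, we obtain a zero of odd order within $T^{3/4+\varepsilon}$
of every large height $T$.
\medskip

The proof of Theorem~\ref{thm_2} uses two symmetries that also underlie
\cite{KP11}: multiplication by $e^{2\pi ix}$ fixes every measure on the
integers, and the functional equation conjugates this multiplication into a
second operator. We study them at $x\asymp T^{d/2}$ and frequency $T$.
There, each moves points of phase space by a relative amount $T^{d/2-1}$,
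which is small precisely when $d<2$. As in Zassenhaus's argument for discrete
groups \cite{Za}, iterated commutators are closer still to the identity.
After a bounded number of steps, the commutator differs from the identity by a
small multiple of an elliptic operator, provided that $d$ is not an integer.
An invariant vector must then be negligible.

Section~\ref{section_2} constructs the two symmetries and the invariant vector,
and Section~\ref{section_3} computes the commutators.
These are combined in Section~\ref{section_4} to give Theorem~\ref{thm_2}.
Section~\ref{section_5} deduces Theorems~\ref{thm_1} and~\ref{thm_3},
and Section~\ref{section_6} contains the application to zeros.

\section{Two symmetries of a Dirichlet series}\label{section_2}

\subsection{Notation}

In Sections~\ref{section_2}--\ref{section_4}, we assume the hypotheses of
Theorem~\ref{thm_2}. Its conclusion is trivial for bounded $T$,
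so $T$ runs over large regular heights.
Functions and operators may depend on $T$, but implied constants do not.
The symbol $\Oi$ means $O(T^{-N})$ for every $N$.
Unless stated otherwise, estimates for functions are in $L^2(\R)$
and estimates for operators are in operator norm. We write
\[
\widehat v(\tau)=\int_{-\infty}^\infty v(y)e^{-i\tau y}\,dy,\qquad
v^*(y)=\overline{v(-y)},\qquad D=-i\,\frac{d}{dy}.
\]
The operator $M(D)$ multiplies $\widehat v$ by $M$.
Its convolution kernel is denoted by $\check M$. Set
\[
H=\tfrac13T^\theta,\qquad X=e^{\Theta'(T)/2}\asymp T^{d/2},\qquad
h=\frac1T,\qquad \epsilon=\frac XT .
\]
With $\delta=\min(\theta-d/2,1-\theta)\in(0,1/2)$, we have
\begin{equation}\label{eq_201}
X/H,\quad H/T,\quad 1/H,\quad \epsilon\ \ll\ T^{-\delta}.
\end{equation}
Put $y_n=\log(n/X)$. Fix $R\ge2$ such that $|y_n|\le R-1$
for all $n$ in the range of Theorem~\ref{thm_2}.
Fix a real $p\in C_c^\infty(\R)$ with $p(y)=2\pi e^y$ for $|y|\le R+2$.

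Let $\chi_0\in C_c^\infty(-1/2,1/2)$ be real and equal to $1$ on $[-1/4,1/4]$,
and define
\[
\varphi(\xi)=\chi_0(\xi)\,
\frac{\Theta(T+T\xi)-\Theta(T)-\Theta'(T)T\xi}{T}.
\]
By \eqref{eq_102}, every derivative of $\varphi$ is bounded uniformly in $T$.
Moreover, $\varphi'(0)=0$ and
\begin{equation}\label{eq_202}
\partial_\xi^j\bigl(\varphi'(\xi)-d\log(1+\xi)\bigr)\ll_j h
\qquad(|\xi|\le1/4,\ j\ge0).
\end{equation}
Identifying functions of $y$ with multiplication operators,
we define unitary operators
\begin{equation}\label{eq_203}
S=e^{iXp},\qquad E=e^{i\varphi(hD)/h},\qquad V=E^{-1}e^{iXp^*}E .
\end{equation}

\subsection{Functions that are negligible on a box}

A family $v\in L^2(\R)$ is \emph{tempered} if $\|v\|\ll T^A$ for some $A$.
For $0<\alpha\le1$, let $\cN_\alpha$ consist of the tempered families $v$
such that, for every $0<\beta<\alpha$,
\begin{equation}\label{eq_204}
v=v_1+v_2+\Oi,\qquad
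v_1=0\text{ on }[-\beta R,\beta R],\quad
\widehat v_2=0\text{ on }[-\beta H,\beta H],
\end{equation}
with $v_1,v_2$ tempered. This is a linear space. It is stable under
$v\mapsto v^*$ and under multiplication by scalars of size $T^{O(1)}$,
and it contains $\cN_1$. For a fixed $\chi\in C_c^\infty(-1,1)$, put
\[
\Pi_\chi=\chi(y/R)\,\chi(D/H).
\]

\begin{lemma}\label{lem_201}
Let $0<\alpha\le1$.
\begin{itemize}
\item[(i)] The operators $e^{\pm iXp}$, $e^{\pm iXp^*}$ and $E^{\pm1}$
preserve $\cN_\alpha$.
\item[(ii)] If $v\in\cN_\alpha$ and $\operatorname{supp}\chi\subset(-\alpha,\alpha)$,
then $\Pi_\chi v=\Oi$.
\item[(iii)] If $v$ is tempered and $\chi=1$ on $[-\alpha,\alpha]$,
then $v-\Pi_\chi v\in\cN_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b$ be one of the functions $e^{\pm iXp}-1$, $e^{\pm iXp^*}-1$.
It is supported in a fixed compact set, and $\|b^{(j)}\|_\infty\ll_jX^j$.
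Integration by parts and \eqref{eq_201} give, for fixed $c>0$,
\begin{equation}\label{eq_205}
\int_{|\tau|>cH}|\widehat b(\tau)|\,d\tau=\Oi .
\end{equation}
Similarly, if $M$ is supported in $[-2H,2H]$ and
$\|M^{(j)}\|_\infty\ll_jT^{-\delta j}$ for all $j$, then
\begin{equation}\label{eq_206}
\int_{|y|>c}|\check M(y)|\,dy=\Oi .
\end{equation}

Decompose $v\in\cN_\alpha$ as in \eqref{eq_204}, and let $\beta'<\beta$.
The function $bv_1$ vanishes on $[-\beta R,\beta R]$.
By \eqref{eq_205} and Young's inequality, $\widehat{bv_2}$ is $\Oi$ in
$L^2(-\beta'H,\beta'H)$. Since $\beta'$ can be arbitrarily close to $\alpha$,
this proves (i) for the multiplication operators.

Next take $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$M(\tau)=\psi(\tau/H)e^{\pm i\varphi(h\tau)/h}$.
For $|\tau|\le2H$, the first derivative of $\varphi(h\tau)/h$ is $O(H/T)$.
Its $j$th derivative, for $j\ge2$, is $O(h^{j-1})=O(T^{-\delta j})$.
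Hence \eqref{eq_206} applies to $M$. In the decomposition
\[
E^{\pm1}(v_1+v_2)=M(D)v_1+\bigl((1-\psi(D/H))E^{\pm1}v_1+E^{\pm1}v_2\bigr),
\]
the first term is $\Oi$ in $L^2(-\beta'R,\beta'R)$, and the Fourier transform
of the second vanishes on $[-\beta H,\beta H]$. This completes (i).

For (ii), choose $\beta$ with $\operatorname{supp}\chi\subset(-\beta,\beta)$.
Then $\Pi_\chi v_2=0$, and $\Pi_\chi v_1=\Oi$ by \eqref{eq_206}
with $M(\tau)=\chi(\tau/H)$. Finally, (iii) follows from
\[
v-\Pi_\chi v=(1-\chi(y/R))\chi(D/H)v+(1-\chi(D/H))v. \qedhere
\]
\end{proof}

\subsection{The invariant vector}

We smooth with the kernel
\[
\kappa(y)=\frac{\sin 2Hy}{\pi y}\,e^{-Hy^2/2},\qquad
\widehat\kappa(\tau)=\frac1{\sqrt{2\pi H}}
\int_{-2H}^{2H}e^{-(\tau-\sigma)^2/(2H)}\,d\sigma .
\]
The function $\widehat\kappa$ is entire. On the real line it takes values in
$[0,1]$, and it is $1+\Oi$ uniformly on $[-3H/2,3H/2]$.
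In every fixed horizontal strip,
\begin{equation}\label{eq_207}
\widehat\kappa(\tau)\ll e^{-(|\Re\tau|-2H)^2/(2H)}\qquad(|\Re\tau|\ge2H).
\end{equation}
Put $c_n=a(n)n^{-1/2-iT}$. Let $\nu$ be the measure with mass $c_n$ at each
point $y_n\in[-R-2,R+2]$. Define $u$ and $w$ by
\[
u=\kappa*\nu,\qquad
\widehat w(\tau)=\mathbf 1_{[-3H,3H]}(\tau)\,
L(\tfrac12+iT+i\tau)\,X^{i\tau}\,\widehat\kappa(\tau).
\]
Both are tempered, by the polynomial growth of $a(n)$ and by (R1).

\begin{proposition}\label{prop_202}
The families $u-w$, $Sw-w$ and $Vw-w$ belong to $\cN_1$.
\end{proposition}

\begin{proof}
Fix $\sigma_0>0$ such that $L$ converges absolutely at $1/2+\sigma_0$,
and let $|y|\le R+1$. Fourier inversion on the line $\Im\tau=-\sigma_0$ gives
\begin{equation}\label{eq_208}
\sum_{n=1}^\infty c_n\kappa(y-y_n)
=\frac1{2\pi}\int_{\Im\tau=-\sigma_0}
L(\tfrac12+iT+i\tau)X^{i\tau}\widehat\kappa(\tau)e^{i\tau y}\,d\tau .
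\end{equation}
If $|y_n|>R+2$, then $|y-y_n|\ge1$ and
\[
|\kappa(y-y_n)|\le e^{-H/4}e^{-\sigma_0|y-y_n|}\ll e^{-H/4}(X/n)^{\sigma_0}.
\]
The left side of \eqref{eq_208} is therefore $u(y)+\Oi$.
On the right, use (R1) to move the segment $|\Re\tau|\le3H$ to the real axis.
The two connecting segments and the two remaining half-lines contribute $\Oi$,
by \eqref{eq_207}. So the right side is $w(y)+\Oi$.
Both estimates are uniform for $|y|\le R+1$, and hence $u-w\in\cN_1$.

Let $b=e^{iXp}-1$. Since $Xp(y_n)=2\pi n$ on the support of $\nu$,
we have $b\nu=0$. Consequently,
\[
\widehat{bu}(\tau)=\frac1{2\pi}\int_{-\infty}^\infty
\widehat b(\tau-\sigma)\bigl(\widehat\kappa(\sigma)-1\bigr)
\widehat\nu(\sigma)\,d\sigma .
\]
Here $\|\widehat\nu\|_\infty\le T^{O(1)}$. For $|\tau|\le H$, the range
$|\sigma|\le3H/2$ contributes $\Oi$ because $\widehat\kappa-1=\Oi$ there.
The remaining range contributes $\Oi$ by \eqref{eq_205}.
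Thus $Su-u\in\cN_1$, and Lemma~\ref{lem_201}(i) gives $Sw-w\in\cN_1$.

For $|\tau|\le3H$, we have
$\Theta(T+\tau)-2\tau\log X=\Theta(T)+\varphi(h\tau)/h$. Hence (R2) gives
\[
\widehat w(\tau)=\omega\,e^{-i\varphi(h\tau)/h}\,\overline{\widehat w(\tau)},
\qquad\omega=\omega_Te^{-i\Theta(T)},
\]
that is, $Ew=\omega w^*$. Applying $v\mapsto v^*$ to $Sw-w$ shows that
$(e^{-iXp^*}-1)w^*\in\cN_1$. By Lemma~\ref{lem_201}(i),
\[
Vw-w=-\omega E^{-1}e^{iXp^*}(e^{-iXp^*}-1)w^*\in\cN_1. \qedhere
\]
\end{proof}

\section{Iterated commutators}\label{section_3}

\subsection{Commutators of the generators}

Let $\cS$ be the space of smooth functions $b(y,\xi)$ on $\R^2$,
depending on $T$, such that $b$ and each of its derivatives are bounded
uniformly in $T$. Put
\[
\Op(b)v(y)=\frac1{2\pi}\int_{-\infty}^\infty
b(y,h\tau)\widehat v(\tau)e^{i\tau y}\,d\tau .
\]
We use two standard facts \cite[Chapter~4]{Zw}.
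First, $\|\Op(b)\|\ll1$ for $b\in\cS$. Second, for $b_1,b_2\in\cS$,
\begin{equation}\label{eq_301}
\frac ih[\Op(b_1),\Op(b_2)]
=\Op(\partial_\xi b_1\,\partial_yb_2-\partial_yb_1\,\partial_\xi b_2+hb_3)
\quad\text{with }b_3\in\cS .
\end{equation}

Let $P$ be multiplication by $p$, and let $Q=E^{-1}p^*E$.
These operators are bounded and self-adjoint. Since $X=\epsilon/h$, we have
\[
S=e^{i\epsilon P/h},\qquad V=e^{i\epsilon Q/h}.
\]
Define $Z_0=Q$ and $Z_{j+1}=(i/h)[P,Z_j]$.

\begin{lemma}\label{lem_301}
For each $j\ge0$, we have $Z_j=\Op(q_j)$ with $q_j\in\cS$, and
\begin{equation}\label{eq_302}
q_j(y,0)=(-1)^j(2\pi)^{j+1}\,d(d-1)\cdots(d-j+1)\,e^{(j-1)y}+O(h)
\qquad(|y|\le R).
\end{equation}
\end{lemma}

\begin{proof}
From $De^{i\sigma y}=e^{i\sigma y}(D+\sigma)$, we obtain
\[
E^{-1}e^{i\sigma y}E
=e^{i\sigma y}\exp\Bigl(-i\sigma\int_0^1\varphi'(hD+sh\sigma)\,ds\Bigr).
\]
Fourier inversion for $p^*$ then gives $Q=\Op(q_0)$, where
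\[
q_0(y,\xi)=\frac1{2\pi}\int_{-\infty}^\infty\widehat{p^*}(\sigma)
\exp\Bigl(i\sigma y-i\sigma\int_0^1\varphi'(\xi+sh\sigma)\,ds\Bigr)d\sigma .
\]
Replacing the inner integral by $\varphi'(\xi)$ changes the exponent,
and each of its $\xi$-derivatives, by $O(h\sigma^2)$.
As $\widehat{p^*}$ decays rapidly, it follows that $q_0\in\cS$ and
$q_0-p(\varphi'(\xi)-y)\in h\cS$.
By \eqref{eq_301} and induction, $Z_j=\Op(q_j)$ with
\[
q_j-(-p'(y))^j\,\partial_\xi^j\bigl[p(\varphi'(\xi)-y)\bigr]\in h\cS .
\]
For $|y|\le R$ and small $\xi$, we have $p'(y)=2\pi e^y$ and
$p(\varphi'(\xi)-y)=2\pi e^{-y}e^{\varphi'(\xi)}$.
By \eqref{eq_202}, the derivatives of $e^{\varphi'(\xi)}$ at $0$
agree with those of $(1+\xi)^d$ up to $O(h)$. This gives \eqref{eq_302}.
\end{proof}

\subsection{Commutators of the symmetries}

Since $d<2$, we can fix an integer $\ell$ with $\ell(1-d/2)\ge1$. Then
\begin{equation}\label{eq_303}
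\epsilon^\ell\ll h .
\end{equation}
Define $W_0=V$ and $W_{j+1}=SW_jS^{-1}W_j^{-1}$.

\begin{proposition}\label{prop_302}
We have
\[
\frac{h}{i\epsilon^{\ell+1}}\,(W_\ell-I)=Z_\ell+O(\epsilon).
\]
\end{proposition}

\begin{proof}
For $0\le s\le1$, define $W_j(s)$ by the same recursion, with $e^{isP/h}$ and
$e^{isQ/h}$ in place of $S$ and $V$. Thus $W_j=W_j(\epsilon)$. Put
\[
G(s)=\frac hi\,W_\ell'(s)W_\ell(s)^{-1}.
\]
We claim that, uniformly in $T$,
\begin{equation}\label{eq_304}
G(s)=(\ell+1)s^\ell Z_\ell+O(s^{\ell+1}).
\end{equation}

First fix $T$. All our operators are then given by norm-convergent power series
in $s$. The identity $ABA^{-1}B^{-1}-I=[A-I,B-I]A^{-1}B^{-1}$
gives, by induction,
\[
W_j(s)=I+\frac ih\,s^{j+1}Z_j+O_T(s^{j+2}).
\]
Hence the Taylor polynomial of $G$ of degree $\ell$ at $0$ is
$(\ell+1)s^\ell Z_\ell$.

It remains to bound the Taylor remainder uniformly.
Write $W_\ell(s)=U_1\cdots U_J$, where $U_j=e^{isA_j/h}$,
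$A_j\in\{\pm P,\pm Q\}$, and $J$ depends only on $\ell$. Then
\begin{equation}\label{eq_305}
G(s)=\sum_{j=1}^J(U_1\cdots U_{j-1})\,A_j\,(U_1\cdots U_{j-1})^{-1}.
\end{equation}
By \eqref{eq_301} and Lemma~\ref{lem_301}, the map
$\mathcal D_j:A\mapsto(i/h)[A_j,A]$ preserves $\Op(\cS)$.
The $n$th derivative of $U_jAU_j^{-1}$ in $s$ is
$U_j(\mathcal D_j^nA)U_j^{-1}$, and $U_j$ is unitary.
For $A\in\Op(\cS)$, Taylor's formula therefore gives
\[
U_jAU_j^{-1}=\sum_{n=0}^{\ell}\frac{s^n}{n!}\,\mathcal D_j^nA+O(s^{\ell+1})
\]
uniformly in $T$. Apply this to each term of \eqref{eq_305}, starting from the
innermost conjugation. At every step the coefficients stay in $\Op(\cS)$,
and the earlier remainders keep their norms.
So $G(s)$ is a polynomial in $s$ of degree at most $\ell$, up to a uniform
error $O(s^{\ell+1})$. This polynomial must be the Taylor polynomial,
and \eqref{eq_304} follows.

Now we have
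\[
W_\ell(s)-I=\frac ih\int_0^sG(s')W_\ell(s')\,ds'.
\]
For $0\le s\le\epsilon$, \eqref{eq_304} and \eqref{eq_303} show that
$\|W_\ell(s)-I\|\ll\epsilon^{\ell+1}/h\ll\epsilon$.
Inserting this bound into the integral yields
$W_\ell(\epsilon)-I=(i/h)\bigl(\epsilon^{\ell+1}Z_\ell+O(\epsilon^{\ell+2})\bigr)$.
\end{proof}

\section{The local obstruction}\label{section_4}

\subsection{An elliptic estimate}

\begin{proposition}\label{prop_401}
For every $\chi\in C_c^\infty(-1,1)$, we have $\Pi_\chi w=\Oi$.
\end{proposition}

\begin{proof}
Let $Y=h(i\epsilon^{\ell+1})^{-1}(W_\ell-I)$.
By Lemma~\ref{lem_201}(i), $Y$ preserves every $\cN_\alpha$.
The operators $S^{\pm1}$ and $V^{\pm1}$ act on tempered families modulo $\cN_1$,
and they fix the class of $w$ by Proposition~\ref{prop_202}.
The word $W_\ell$ therefore fixes it as well, so
\begin{equation}\label{eq_401}
Yw\in\cN_1 .
\end{equation}

Put $\eta(y)=q_\ell(y,0)$. Since $d$ is not an integer, \eqref{eq_302} gives
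\begin{equation}\label{eq_402}
|\eta(y)|\gg1\qquad(|y|\le R).
\end{equation}
We next show that, for every fixed $\chi\in C_c^\infty(-1,1)$,
\begin{equation}\label{eq_403}
\Pi_\chi Y=\eta\,\Pi_\chi+O(T^{-\delta}).
\end{equation}
Write $q_\ell=\eta+\xi b$, where
$b(y,\xi)=\int_0^1(\partial_\xi q_\ell)(y,s\xi)\,ds$ belongs to $\cS$. Then
\[
Z_\ell-\eta=\Op(b)\,hD=hD\,\Op(b)+ih\Op(\partial_yb),
\]
so $\chi(D/H)(Z_\ell-\eta)=O(H/T)$.
The commutator $[\chi(D/H),\eta]$ has integral kernel
$H\check\chi(H(y-y'))(\eta(y')-\eta(y))$.
Its norm is $O(1/H)$ by Young's inequality, because $\eta'$ is bounded.
These estimates, Proposition~\ref{prop_302} and \eqref{eq_201}
prove \eqref{eq_403}.

Choose $\chi_1=\chi,\chi_2,\chi_3,\dots$ in $C_c^\infty(-1,1)$ and numbers
$\alpha_j<1$ such that $\operatorname{supp}\chi_j\subset(-\alpha_j,\alpha_j)$
and $\chi_{j+1}=1$ on $[-\alpha_j,\alpha_j]$. Write $\Pi_j=\Pi_{\chi_j}$.
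By Lemma~\ref{lem_201}(iii), $w-\Pi_{j+1}w\in\cN_{\alpha_j}$.
With \eqref{eq_401}, this gives $Y\Pi_{j+1}w\in\cN_{\alpha_j}$.
Lemma~\ref{lem_201}(ii) now yields
\[
\Pi_j\Pi_{j+1}w=\Pi_jw+\Oi,\qquad \Pi_jY\Pi_{j+1}w=\Oi .
\]
Apply \eqref{eq_403}, with $\chi_j$ in place of $\chi$, to $\Pi_{j+1}w$.
Since $\Pi_jw$ is supported in $[-R,R]$, \eqref{eq_402} gives
\[
\|\Pi_jw\|\ll\|\eta\,\Pi_jw\|\ll_j T^{-\delta}\|\Pi_{j+1}w\|+\Oi .
\]
After $J$ steps, we obtain $\|\Pi_1w\|\ll_JT^{-\delta J}\|w\|+\Oi$.
This proves the proposition, as $J$ is arbitrary and $w$ is tempered.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_2}}

Take a nonnegative $\chi\in C_c^\infty(-1,1)$ with $\chi(y/R)=1$ for
$|y|\le R-1/2$. Propositions~\ref{prop_202} and~\ref{prop_401} and
Lemma~\ref{lem_201}(ii) give $\Pi_\chi u=\Oi$.
Since $\widehat\kappa=1+\Oi$ on $[-H,H]$, we also have
$\chi(D/H)u=\chi(D/H)\nu+\Oi$. Therefore
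\begin{equation}\label{eq_404}
\sum_{|y_j|\le R+2}c_j\,H\check\chi\bigl(H(y-y_j)\bigr)=\Oi
\quad\text{in }L^2(-R+\tfrac12,R-\tfrac12).
\end{equation}
Let $|y_n|\le R-1$, and restrict \eqref{eq_404} to $|y-y_n|\le1/H$.
For $j\ne n$, we have $|y_j-y_n|\gg1/X$, and so $H|y-y_j|\gg T^\delta$.
Since $\check\chi$ decays rapidly and $\sum_{|y_j|\le R+2}|c_j|\le T^{O(1)}$,
the terms with $j\ne n$ contribute $\Oi$. Hence
\[
|c_n|\,H^{1/2}\,\|\check\chi\|_{L^2(-1,1)}=\Oi
\]
uniformly in $n$. As $\check\chi(0)>0$, we conclude that $a(n)=\Oi$.
\hfill$\Box$

\begin{corollary}\label{cor_402}
Under the hypotheses of Theorem~\ref{thm_2}, if every large $T$ is regular,
then $L=0$.
\end{corollary}

\begin{proof}
Taking $T=n^{2/d}$ gives $a(n)\ll_Nn^{-N}$ for all $N$.
Thus $L(1/2+it)$ is uniformly almost periodic and has a bounded derivative.
If $L\ne0$, there are $c>0$ and arbitrarily large $T$ with $|L(1/2+iT)|\ge c$.
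Logarithmic differentiation of (R2) at $t=T$ then gives $\Theta'(T)=O(1)$,
contrary to \eqref{eq_102}.
\end{proof}

\section{$L$-data of degree less than two}\label{section_5}

\subsection{Regular heights of an $L$-datum}

We recall the results of Booker that we need.
Let $F=(f,K,m)$ be an $L$-datum of degree $d$.
By (A1), the series $L_F(s)$ converges absolutely for $\Re s>1$.
By \cite[Proposition~2.1 and \S2.2]{Bo}, there is a function $\gamma_F$ on
$\Re s\ge1/2$ of the form
\begin{equation}\label{eq_501}
\log\gamma_F(s)=\frac d2\log\Gamma(s)
+\mu\log\frac{\Gamma((s+1)/2)}{\Gamma(s/2)}
+\lambda_0+\lambda_1s+\int_0^\infty K_0(x)e^{-(s-1/2)x}\,dx,
\end{equation}
where $\mu,\lambda_0\in\C$, $\lambda_1\in\R$ and $K_0$ is a Schwartz function,
with the following property.
\begin{itemize}
\item[(B1)] For some $T_0$ and $A>0$, the function $\Lambda_F=\gamma_FL_F$
continues meromorphically to $\Im s\ge T_0$. There it is a quotient $G_1/G_2$ of
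holomorphic functions that are $O(\exp(|s|^A))$, it satisfies
$\Lambda_F(s)=\overline{\Lambda_F(1-\bar s)}$,
and its order at $1/2+iz$ is $m(z)$.
\end{itemize}
We also use \cite[Theorems~1.6 and~1.7]{Bo}:
\begin{itemize}
\item[(B2)] If $\sum_n|a_F(n)|n^{-1/2}<\infty$, then $F=(0,0,0)$.
\item[(B3)] Theorem~\ref{thm_1} holds for $d<5/3$.
\end{itemize}

Put $\Theta_F(t)=2\Im\log\gamma_F(1/2+it)$.
Integration by parts shows that the $j$th derivative of
$\int_0^\infty K_0(x)e^{-itx}dx$ is $O(t^{-j-1})$.
Thus \eqref{eq_501} and Stirling's formula show that $\Theta_F$ is a phase of
degree $d$. They also give
\begin{equation}\label{eq_502}
\log|\gamma_F(\sigma+it)|=-\frac{\pi d}{4}\,t+O(\log t)
\qquad(1/2\le\sigma\le2,\ t\ge2).
\end{equation}

\begin{proposition}\label{prop_501}
Let $0<\theta<1$. There is $C>0$ with the following property.
If $T$ is large and $m(z)\ge0$ whenever $|\Re z-T|\le3T^\theta$,
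then $T$ is regular for $L_F$, with phase $\Theta_F$ and constants $\theta,C$.
\end{proposition}

\begin{proof}
By (B1), $\Lambda_F$ is holomorphic for $|\Im s-T|\le3T^\theta$
and real on the critical line.
Hence $L_F=\Lambda_F/\gamma_F$ has the continuation required in (R1),
and (R2) holds with $\omega_T=1$. Only the bound in (R1) remains.

We begin with a crude bound.
Fix $s_0$ with $\Im s_0\ge T_0+1$ and $G_2(s_0)\ne0$.
Let $\Delta$ be the disc with center $\Re s_0+i(T_0+T)$ and radius $T$.
Choose $C_1$ such that $\log|G_1|$ and $\log|G_2|$ are at most $C_1T^A$ on
$\Delta$. The function $U=C_1T^A-\log|G_2|$ is nonnegative and superharmonic on
$\Delta$. It satisfies $\log|\Lambda_F|\le U$ and $U(s_0)\ll T^A$.
A M\"obius map $\phi$ from $\Delta$ onto the unit disc with $\phi(s_0)=0$
satisfies $|\phi'|\ge1/(4T^2)$. The mean value inequality gives
\[
\iint_\Delta U\le16T^4\iint_\Delta U\,|\phi'|^2\le16\pi T^4\,U(s_0)\ll T^{A+4}.
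\]
Let $\mathcal R$ be the rectangle $-1\le\sigma\le2$, $|t-T|\le2T^\theta$,
where $s=\sigma+it$. Unit discs centered in $\mathcal R$ lie in $\Delta$,
and $\log|\Lambda_F|$ is subharmonic on them.
It follows that $\log|\Lambda_F|\le O(T^{A+4})$ on $\mathcal R$.

The subharmonic function $\log|\Lambda_F(s)|+\pi dt/4$ is therefore at most
$O(T^{A+4})$ on $\mathcal R$. It is at most $O(\log T)$ on the side $\sigma=2$
by \eqref{eq_502}, and on the side $\sigma=-1$ by the functional equation.
For a suitable $C_2$, the maximum principle bounds it on $\mathcal R$ by the
harmonic function
\[
C_2\log T+C_2T^{A+4}\cos\Bigl(\frac{\sigma-1/2}{2}\Bigr)
\frac{\cosh((t-T)/2)}{\cosh T^\theta}.
\]
For $|t-T|\le T^\theta$, the second term tends to $0$.
With \eqref{eq_502}, this gives $|L_F(s)|\le T^C$ for $1/2\le\sigma\le2$ and
$|t-T|\le T^\theta$. For $\sigma\ge2$, the function $L_F$ is bounded.
\end{proof}

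\subsection{Proof of Theorem~\ref{thm_1}}

By (B3), it suffices to exclude $5/3\le d<2$.
Suppose that $F$ is positive and has such a degree, and fix $d/2<\theta<1$.
Every large $T$ is regular by Proposition~\ref{prop_501}.
Corollary~\ref{cor_402} gives $L_F=0$, which contradicts $a_F(1)=1$.
\hfill$\Box$

\subsection{Proof of Theorem~\ref{thm_3}}

Since $d\ne0$, (B2) shows that $|a_F(n)|\ge1/n$ for infinitely many $n$.
Take a large such $n$, and put $T=n^{2/d}$.
For every $T'\in[T,2T]$, we have $\frac12(T')^{d/2}\le n\le(T')^{d/2}$.
By Theorem~\ref{thm_2} with $B=N=2$, no such $T'$ is regular.
Proposition~\ref{prop_501} then provides, for each $T'\in[T,2T]$,
a point $z$ with $m(z)<0$ and $|\Re z-T'|\le6T^\theta$.
Letting $T'$ run through points of $[5T/4,7T/4]$ spaced $13T^\theta$ apart
proves the theorem.
\hfill$\Box$

\section{Application to zeros of automorphic $L$-functions}\label{section_6}

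We use the following standard properties of the function $\mathcal L$ in
Theorem~\ref{thm_4}; see \cite[Chapter~5]{IK}.
For $\Re s>1$, it is an absolutely convergent product
$\prod_pP_p(p^{-s})^{-1}$ over the primes, where $P_p$ is a polynomial with
$P_p(0)=1$ whose degree is $r$ for all but finitely many $p$.
For large $\Im s$, it is holomorphic, and it is bounded by a power of $\Im s$
in $\Re s\ge1/2$. Finally,
\begin{equation}\label{eq_601}
\mathcal L(\tfrac12+it)=\omega\,e^{-i\Phi(t)}\,\overline{\mathcal L(\tfrac12+it)},
\qquad
\Phi(t)=t\log\mathfrak q+2\Im\log\mathcal L_\infty(\tfrac12+it).
\end{equation}
Here $|\omega|=1$, $\mathfrak q$ is the conductor,
and $\mathcal L_\infty$ is the gamma factor.
By Stirling's formula, $\Phi$ is a phase of degree $r$.

Define $L(s)=\mathcal L(s)^{1/k}=\sum a(n)n^{-s}$ for $\Re s>1$ by the Euler
product. Then $\Theta=\Phi/k$ is a phase of degree $d=r/k\in(1,2)$.

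\subsection{Coefficients of the root}

\begin{lemma}\label{lem_601}
There are constants $A,B$ such that, for every $x\ge2$,
some $n\in[x,Bx]$ satisfies $|a(n)|\ge x^{-A}$.
\end{lemma}

\begin{proof}
Fix a prime $p$ for which $P_p(z)=\sum_{j=0}^re_jz^j$ has degree $r$.
The series $g(z)=P_p(z)^{-1/k}=\sum_{l\ge0}a(p^l)z^l$ satisfies
$kP_pg'+P_p'g=0$. The coefficient of $z^{l+r-1}$ in this equation gives
\[
e_r(kl+r)\,a(p^l)=-\sum_{j=0}^{r-1}e_j\bigl(k(l+r-j)+j\bigr)\,a(p^{l+r-j})
\qquad(l\ge0).
\]
Thus $M_l=\max_{0\le j<r}|a(p^{l+j})|$ satisfies $M_l\le C_3M_{l+1}$,
with $C_3\ge1$ independent of $l$. Since $M_0\ge1$, we obtain $M_l\ge C_3^{-l}$.
Now take the least $l$ with $p^l\ge x$, and put $B=p^r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_4}}

Let $T$ be large, and suppose that every zero of $\mathcal L$ with
$|\Im s-T|\le T^\theta$ has order divisible by $k$.
Then $L$ continues holomorphically to a neighborhood of the half-strip in (R1).
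It is bounded on the half-strip by $T^C$, with $C$ independent of $T$.

The function $G(t)=e^{i\Theta(t)/2}L(1/2+it)$ is real analytic for
$|t-T|\le T^\theta$. By \eqref{eq_601},
\[
\prod_{\lambda^k=\omega}\bigl(G-\lambda\overline G\bigr)
=G^k-\omega\overline G^{\,k}=0 .
\]
One of the factors vanishes identically, and this is (R2). So $T$ is regular.
For large $T$, Theorem~\ref{thm_2} now contradicts Lemma~\ref{lem_601}
with $x=T^{d/2}$.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BR}
R. Balasubramanian and R. Raghunathan,
\emph{Beyond the extended Selberg class: $1<d_F<2$}, preprint.

\bibitem{Bo}
A. R. Booker,
\emph{$L$-functions as distributions},
Math. Ann. \textbf{363} (2015), 423--454.
Numbering as in arXiv:1308.3067.

\bibitem{CG}
J. B. Conrey and A. Ghosh,
\emph{On the Selberg class of Dirichlet series: small degrees},
Duke Math. J. \textbf{72} (1993), 673--693.

\bibitem{IK}
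H. Iwaniec and E. Kowalski,
\emph{Analytic Number Theory},
Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{KP99}
J. Kaczorowski and A. Perelli,
\emph{On the structure of the Selberg class, I: $0\le d\le1$},
Acta Math. \textbf{182} (1999), 207--241.

\bibitem{KP02}
J. Kaczorowski and A. Perelli,
\emph{On the structure of the Selberg class, V: $1<d<5/3$},
Invent. Math. \textbf{150} (2002), 485--516.

\bibitem{KP11}
J. Kaczorowski and A. Perelli,
\emph{On the structure of the Selberg class, VII: $1<d<2$},
Ann. of Math. (2) \textbf{173} (2011), 1397--1441.

\bibitem{So}
K. Soundararajan,
\emph{Degree 1 elements of the Selberg class},
Expo. Math. \textbf{23} (2005), 65--70.

\bibitem{We}
A. Weil,
\emph{Sur les ``formules explicites'' de la th\'eorie des nombres premiers},
Comm. S\'em. Math. Univ. Lund, Tome suppl\'ementaire (1952), 252--265.

\bibitem{Za}
H. Zassenhaus,
\emph{Beweis eines Satzes \"uber diskrete Gruppen},
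Abh. Math. Sem. Univ. Hamburg \textbf{12} (1937), 289--312.

\bibitem{Zw}
M. Zworski,
\emph{Semiclassical Analysis},
Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
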